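\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{geometry,amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}

\begin{document}

\title{Low Entropy and Generic Mean Curvature Flow in High Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for large $N$ every embedded two-sphere in $\R^N$ of entropy less than $2$ has a piecewise mean curvature flow which runs until extinction and has only multiplicity one spherical and cylindrical singularities. No curvature condition is assumed. For orientable surfaces of any genus and codimension, the only possible obstruction is a non-round $F$-stable self shrinker. As an application, an orientable surface in $\R^4$ of entropy less than $2$ is ribbon unless such a shrinker exists with no larger entropy.
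\end{abstract}

\maketitle

\section{Introduction.}

The entropy $\lambda(M)$ of Colding and Minicozzi \cite{CM} restricts the singularities that the mean curvature flow of $M$ can form. Write $\Lambda_k=\lambda(\mathbb S^k)$, so that
$$\Lambda_2=4/e<\Lambda_1=\sqrt{2\pi/e}<2.$$
Mramor and Wang \cite{MW} showed that for mean convex hypersurfaces an entropy bound can replace 2-convexity in the flow with surgery. In low dimensions mean convexity can also be dropped after a perturbation \cite{CCMS,DH}. These arguments use that a hypersurface has two sides and that disjoint flows stay disjoint.

In higher codimension neither fact is available, and flows with surgery have been constructed under pointwise curvature pinching \cite{Ng}. Here we show that for two-spheres of large codimension an entropy bound alone gives a flow with the singularities of a 2-convex one. A \emph{piecewise flow} is a weak mean curvature flow which is interrupted finitely often by a small local isotopy, called a \emph{jump} (Definition \ref{pw}). A singular point is \emph{round} if it has a tangent flow which is a multiplicity one shrinking $\mathbb S^2$ or $\mathbb S^1\times\R$.

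\begin{thm}\label{main}
There is a number $N_0$ with the following property. Let $N\ge N_0$, let $M\subset\R^N$ be a smoothly embedded two-sphere with $\lambda(M)<2$, and let $\gamma>0$. Then there is a piecewise flow from $M$, with jumps of size at most $\gamma$, which has entropy at most $\lambda(M)$, becomes extinct in finite time, and has only round singularities.
\end{thm}

Entropy does not depend on the ambient space, so the theorem applies to a sphere in any $\R^N$ if the jumps may use additional directions. This gives the following.

\begin{cor}\label{bound}
For every $N$, an embedded two-sphere $M\subset\R^N$ has $\lambda(M)\ge\Lambda_2$, with equality only if it is round. If $\lambda(M)\le\Lambda_1$, the flow of Theorem \ref{main} is smooth until it shrinks to a round point.
\end{cor}

For self shrinking spheres the inequality is due to S. Wang \cite{SW}. The genus and the codimension enter only one step of our proof, and the remaining steps give a general statement.

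\begin{thm}\label{general}
Let $M\subset\R^N$, $N\ge3$, be a closed orientable embedded surface of genus $g$ with $\lambda(M)<2$. Then at least one of the following holds:
\begin{enumerate}
\item the conclusion of Theorem \ref{main} holds for $M$;
\item there is a smooth, properly embedded, orientable, $F$-stable self shrinker in $\R^N$, other than a plane or round sphere, with genus at most $g$ and entropy at most $\lambda(M)$.
\end{enumerate}
\end{thm}

Surfaces may be disconnected, and the genus is the sum over components. In $\R^4$, where surfaces can be knotted, we obtain:

\begin{thm}\label{knots}
Let $M\subset\R^4$ be a closed orientable embedded surface with $\lambda(M)<2$, and suppose that alternative (2) of Theorem \ref{general} does not hold. Then $M$ is ribbon. If also $\lambda(M)\le\Lambda_1$, then $M$ is a trivial link of two-spheres.
\end{thm}

We have not been able to exclude alternative (2) in $\R^4$, so Theorem \ref{knots} is conditional. The other three statements are not.

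Piecewise flows were introduced in \cite{CM} for surfaces in $\R^3$, under hypotheses which make the singularities compact. Stability in higher codimension was developed in \cite{ALW,CMe}, among others. Removing a singularity by a local drop in density is the idea behind \cite{CCMS}. Q. Sun \cite{Su} used extra dimensions to make closed curves shrink to round points. Braxton, Lee and Zhu \cite{BLZ} found an $F$-stable M\"obius band in $\R^4$, so non-round stable shrinkers do exist.

The new ingredient here is a jump whose effect on Gaussian area, at every relevant center and scale, is paid for by the dissipation in the spacetime region just before it. Huisken's monotonicity then survives any number of jumps. This lets us rule out all non-round singularities, at all times, using jumps above one fixed scale.

Section 2 collects background. Section 3 proves Theorems \ref{main} and \ref{general} and Corollary \ref{bound}. Section 4 treats knotted surfaces, and Section 5 lists what is left open.

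\section{Preliminaries.}

We recall weak flows, then self shrinkers, and then ribbon surfaces. Throughout, $N$ and $\Lambda<2$ are fixed, and constants may depend on them.

\subsection{Entropy and weak mean curvature flow}
Let
$$\rho_{x,\tau}(y)=\frac1{4\pi\tau}e^{-|y-x|^2/4\tau},\qquad F_{x,\tau}(M)=\int_M\rho_{x,\tau},\qquad\lambda(M)=\sup_{x,\tau}F_{x,\tau}(M).$$
For a flow $\cM=(M_t)$, a center $X=(x,T)$, and a subset $E$ of $\{t<T\}$, put
$$\Theta_X(t)=F_{x,T-t}(M_t),\qquad D_X(E)=\iint_{\cM\cap E}\Big|\vec H+\frac{(y-x)^\perp}{2(T-t)}\Big|^2\rho_{x,T-t}.$$
We write $D_X[t_1,t_2]$ when $E=\R^N\times[t_1,t_2]$. The parabolic rescaling of $\cM$ about $X$ is denoted by $s^{-1}(\cM-X)$.

We call a two-dimensional integral Brakke flow \emph{standard} if almost every slice is a mod $2$ cycle and the flow is smooth in a spacetime neighborhood of each point of Gaussian density one. We use the following known facts.
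\begin{enumerate}
\item[(B1)] Every closed embedded surface is the initial slice of a standard flow, which agrees with the classical flow while the latter exists and becomes extinct in finite time \cite{Il,Wc,ScW}.
\item[(B2)] Standard flows of bounded entropy subconverge to a standard flow. The convergence is smooth near regular points of the limit \cite{Il,Wc,ScW}.
\item[(B3)] We have $\Theta_X(t_2)+D_X[t_1,t_2]\le\Theta_X(t_1)$, and the flow is self similar if $\Theta_X$ is constant \cite{Hu,Ws}.
\item[(B4)] There is $\epsilon_0\in(0,1)$ such that singular points have density at least $1+3\epsilon_0$ and nonflat shrinkers have entropy at least $1+3\epsilon_0$. Smooth flows whose ratios $\Theta$ are below $1+3\epsilon_0$ satisfy interior curvature estimates \cite{Wr,ScW}.
\end{enumerate}
A time is \emph{regular} if its slice contains no singular point.

\begin{defn}\label{pw}
A piecewise flow consists of standard flows on intervals $[0,t_1]$, $[t_1,t_2],\dots,[t_m,\infty)$, each $t_k$ being a regular time. At time $t_k$ the surface is replaced by its image under a diffeomorphism $y\mapsto y+r_kW_k((y-x_k)/r_k)$, where $W_k$ is a smooth compactly supported vector field. The size of this jump is $\|W_k\|_{C^2}$.
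\end{defn}

\subsection{Self shrinkers and their stability}
A self shrinker satisfies $\vec H=-y^\perp/2$, and it generates the flow $\Sigma_t=\sqrt{-t}\,\Sigma$. Let $\cS$ be the set of smooth properly embedded two-dimensional shrinkers of entropy at most $\Lambda$ other than planes, round spheres and round cylinders. Let $\cS_g\subset\cS$ consist of those which are orientable of genus at most $g$.

\begin{lem}\label{cpt}
\begin{enumerate}
\item A nonzero integral $2$-varifold of entropy less than $2$ which is a mod $2$ cycle and satisfies $\vec H=-y^\perp/2$ is a smooth, connected, properly embedded surface of multiplicity one.
\item For a compact standard flow of entropy less than $2$, the singular times form a closed null set.
\item $\cS$ and $\cS_g$ are compact under locally smooth convergence.
\end{enumerate}
\end{lem}

\begin{proof}
A tangent cone of the varifold in (1) is stationary, has density less than $2$, and is a mod $2$ cycle \cite{Wc}. Its link is a geodesic network \cite{AA}. At each point of the link the number of arcs, counted with multiplicity, is even and less than four. So the link is a union of disjoint great circles, and there is only one. Allard's theorem gives smoothness. Each component has $F_{0,1}\ge1$, which gives connectedness.

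By (1), a tangent flow at a singular point comes from a smooth nonflat shrinker. It is not static and splits off at most a line. White's stratification \cite{Ws} shows that the singular set has parabolic dimension at most one, which implies (2).

By (1) and Allard's theorem, a sequence in $\cS$ subconverges smoothly. The limit is not a plane by (B4). It is not a round sphere or cylinder, because a shrinker close to one of these on a large ball is itself one \cite[Theorem 0.11]{CMc}. Orientability and a genus bound pass to smooth limits.
\end{proof}

The second variation of $F_{0,1}$ at a shrinker along a normal field $V$ is
$$Q(V)=\int_\Sigma\Big(|\nabla^\perp V|^2-|\langle A,V\rangle|^2-\tfrac12|V|^2\Big)\rho_{0,1}=-\int_\Sigma\langle LV,V\rangle\rho_{0,1}.$$
Here $Ly^\perp=y^\perp$, and $Le^\perp=\frac12e^\perp$ for constant vectors $e$ \cite{CM,ALW}. We call $\Sigma$ \emph{$F$-unstable} if $Q(V)<0$ for some compactly supported $V$ which is orthogonal in $L^2(\rho_{0,1})$ to $y^\perp$ and to every $e^\perp$. Otherwise it is \emph{$F$-stable}.

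For $\Sigma\in\cS$, $a\in\R$ and $e\in\R^N$ we have
\begin{equation}\label{indep}
(ay+e)^\perp\equiv0\text{ on }\Sigma\quad\Longrightarrow\quad a=0,\ e=0.
\end{equation}
Indeed, the two eigenvalues differ, so $ay^\perp$ and $e^\perp$ vanish separately. If $a\ne0$, then $\Sigma$ is a smooth cone, hence a plane. If $e\neq0$, then $\Sigma$ is the product of a line and an embedded shrinking curve. Such a curve is planar, so it is a line or a circle.

Let $\cK$ be the set of ancient flows in $\R^N\times(-\infty,0)$ which are empty, or lie in an affine three-space and are static planes, shrinking spheres, shrinking cylinders, bowl solitons or ancient ovals.

\begin{thm}\label{class}
An ancient standard flow of finite entropy belongs to $\cK$ if one of its tangent flows at $-\infty$ is empty, or is a multiplicity one plane, round sphere or round cylinder.
\end{thm}

The first two cases follow from (B3). In the other two the flow lies in a three-space by Colding and Minicozzi \cite[Theorem 0.9]{CMc}; see \cite[Corollary 1.20]{CHHW} and \cite[\S1.2]{BL} for this reduction in the setting of Brakke flows. The classification in $\R^3$ is due to Choi, Haslhofer and Hershkovits \cite{CHH}; see also \cite[Theorem 1.2]{BL}.

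\subsection{Ribbon surfaces}
A \emph{$1$-handle} for a closed surface $M$ is an embedded $D^2\times[0,1]$ which meets $M$ exactly in its two end discs. Attaching it means replacing these discs by the tube $\partial D^2\times[0,1]$. A \emph{trivial component} of $M$ is a sphere which bounds an embedded three-ball disjoint from the other components. An orientable surface in $\R^4$ is \emph{ribbon} if it is obtained from a trivial link of spheres by attaching disjoint $1$-handles \cite{Ya}. We count the empty surface as ribbon.

\section{Proof of Theorem 1.1.}

Put $\Lambda=\lambda(M)$ and let $g$ be the genus of $M$. We prove two statements:
\begin{enumerate}
\item If $N$ is large, every element of $\cS_0$ is $F$-unstable.
\item For any $N$ and any closed orientable $M$, if every element of $\cS_g$ is $F$-unstable, then the required piecewise flow exists.
\end{enumerate}
The second is Theorem \ref{general}, and it takes up Sections 3.2--3.5.

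\subsection{Instability in genus zero}
By \cite[Corollary 0.8]{CMc} there is a universal constant $C$ such that a two-dimensional shrinker lies in a subspace of dimension at most $C\lambda(\Sigma)$. Take $N_0>2C$. Then (1) follows from the next proposition. Its nodal argument is classical \cite{Ch} and was used for shrinkers in \cite{Br,SW}. Variations in an unused direction appear in \cite{CMe}.

\begin{prop}\label{unst}
If $\Sigma\in\cS_0$ spans a proper subspace $E\subset\R^N$, then $\Sigma$ is $F$-unstable.
\end{prop}

\begin{proof}
By Brendle's theorem \cite{Br}, a properly embedded genus zero shrinker in $\R^3$ is a plane, round sphere or round cylinder. So $\dim E\ge4$. Fix $p\in\Sigma$ and a nonzero linear function $h$ on $E$ which vanishes on $p$ and on $T_p\Sigma$. On $\Sigma$ it satisfies $\mathcal Lh=-h/2$, where $\mathcal L=\Delta-\frac12\langle y,\nabla\cdot\rangle$, and it vanishes at $p$ to order at least two.

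Hence its zero set divides a neighborhood of $p$ into at least four sectors of alternating sign \cite{Ch}. If $\{h>0\}$ and $\{h<0\}$ were both connected, there would be two loops which meet only at $p$ and cross there. This is impossible in genus zero. So $\{h\neq0\}$ has at least three components $U_1,U_2,U_3$.

Choose a nonzero function $u=h(c_11_{U_1}+c_21_{U_2})$ with $\int u\rho_{0,1}=0$. Integration by parts gives
$$q(u):=\int_\Sigma\big(|\nabla u|^2-\tfrac12u^2\big)\rho_{0,1}=0.$$
Suppose $q\ge0$ on all functions of mean zero. Then $u$ is a minimizer, so $\mathcal Lu=-u/2$. Since $u$ vanishes on $U_3$, this contradicts unique continuation.

So there is a function $v$ of mean zero with $q(v)<0$, and by approximation we may take it smooth and compactly supported. Let $e$ be a unit vector orthogonal to $E$. The normal field $ve$ is orthogonal to $y^\perp$ and to all translations, and $Q(ve)=q(v)<0$.
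\end{proof}

\subsection{Structure of the flow near round singularities}
Let $d$ be a metric for weak convergence of the measures $d\mu_t\,dt$ on $\R^N\times(-\infty,0)$. We will apply the next lemma both to standard flows and to piecewise flows.

\begin{lem}\label{exit}
Let $\cN_i$ be families of measures which converge on $\{t<0\}$ to a round sphere or cylinder shrinking to the spacetime origin. Suppose that for any $s_i\in(0,1]$, every subsequence of $s_i^{-1}\cN_i$ subconverges to an ancient standard flow of entropy at most $\Lambda$. Then all these limits belong to $\cK$.
\end{lem}

\begin{proof}
By (B2), a smooth shrinker whose flow is a limit of elements of $\cK$ is a convex surface in a three-space. So it is flat or round \cite{CM}. As $\cS$ is compact, the flows of its elements therefore have distance at least some $\eta_0>0$ from $\cK$. By Lemma \ref{cpt} and Theorem \ref{class}, an ancient standard flow $\cN$ of entropy at most $\Lambda$ belongs to $\cK$ whenever
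\begin{equation}\label{near}
\sup_{s\ge1}d(s^{-1}\cN,\cK)<\eta_0.
\end{equation}
It is thus enough to show that $\sup_{s\le1}d(s^{-1}\cN_i,\cK)\to0$.

If not, there are $\eta\in(0,\eta_0)$ and, along a subsequence, a largest $s_i\le1$ with $d(s_i^{-1}\cN_i,\cK)=\eta$. Necessarily $s_i\to0$. A limit of $s_i^{-1}\cN_i$ then satisfies \eqref{near} and has distance $\eta$ from $\cK$, a contradiction.
\end{proof}

Let $X$ be a round singular point of a standard flow $\cM$ of entropy at most $\Lambda$, and let $X_i\to X$ and $s_i\to0$. We can choose $\sigma_i\ge s_i$ tending to zero so that $\sigma_i^{-1}(\cM-X_i)$ converges to the round tangent flow. So every limit of $s_i^{-1}(\cM-X_i)$ is in $\cK$. In particular, round points form an open subset of the singular set.

\begin{prop}\label{top}
Let $\cM$ be a compact standard flow of entropy at most $\Lambda$ whose singular points at time $t_0$ are all round. Let $t_1<t_0<t_2$ be regular times close enough to $t_0$, with $M_{t_1}$ orientable. Then $M_{t_1}$ is obtained from $M_{t_2}$ by isotopy, by deleting and adding trivial components, and by attaching $1$-handles.
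\end{prop}

\begin{proof}
Let $S$ be the singular set at time $t_0$. Take regular points tending to $S\times\{t_0\}$ and blow up at their regularity scales. The limit is in $\cK$ and is not flat. So $|\vec H|\to\infty$ at these points, and after rescaling by $|\vec H|$ the flow subconverges smoothly to a sphere, cylinder, bowl or oval.

Say that $p\in M_t$ is the center of a \emph{$\beta$-neck} if the flow, rescaled by $|\vec H(p)|$ about $(p,t)$, is $\beta$-close in $C^{[1/\beta]}$ to a shrinking cylinder on $B_{1/\beta}\times[-1,0]$. By the structure of the models \cite[Section 3]{HK}, there is $C(\beta)$ such that each regular point $p$ close enough to $S\times\{t_0\}$ satisfies one of the following:
\begin{enumerate}
\item[(a)] $p$ is the center of a $\beta$-neck;
\item[(b)] $p$ is interior to a disc, called a cap, which is bounded by a cross section of a $\beta$-neck;
\item[(c)] $p$ lies on a component which is a sphere.
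\end{enumerate}
The pieces in (b) and (c) are close to convex surfaces in a three-space. They have diameter at most $C(\beta)/|\vec H(p)|$, and on them $|\vec H|$ varies by a factor of at most $C(\beta)$. A union of necks is a thin tube around a curve, fibered by its cross sections. Fix a small $\beta$, and then $\alpha$ much smaller than $\beta$ and $C(\beta)^{-2}$.

\emph{The thick part.} For $h$ large, the regular points of $M_{t_0}$ with $|\vec H|\le h$ form a compact set. Cover the level set $\{|\vec H|=h\}$ by the interiors of finitely many annuli, caps and spheres as in (a)--(c), with precision $\alpha$ and with distinct boundary cross sections. Adding these to $\{|\vec H|\le h\}$ gives a compact surface $P$ bounded by cross sections of $\alpha$-necks. For $t$ near $t_0$ it flows smoothly to some $P_t\subset M_t$. Every regular point of $M_t\setminus P_t$ satisfies (a), (b) or (c) with precision $\beta$.

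\emph{The thin part.} Let $Z$ be a compact smooth component of the closure of $M_t\setminus P_t$. Suppose $p\in Z$ is not the center of a $\beta$-neck. By the choice of $\alpha$, the cap or sphere around $p$ does not meet $\partial Z$. Following the chain of necks from a cap, we reach either $\partial Z$ or a second cap. So $Z$ is a disc or a sphere. Otherwise all points of $Z$ are centers of necks, and $Z$ is a tube or a closed chain of necks.

\emph{Tubes persist backwards.} Let $Z_{t_2}$ be a tube or closed chain at time $t_2$, and follow it backwards along normal trajectories. While it remains smooth, it is a component of the same topological type, so all its points are centers of necks. At such points $\partial_t|\vec H|>0$. Thus $|\vec H|$ stays bounded as $t$ decreases, and each point has a smooth backward neighborhood of uniform size. Hence $Z_t$ is smooth on all of $[t_1,t_2]$.

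Let $\widehat M_t$ be the union of $P_t$ and these tubes and chains, with the remaining boundary circles filled by nearly flat discs and the corners rounded. Then $\widehat M_t$ moves by an isotopy for $t\in[t_1,t_2]$. At the times $t_1$ and $t_2$, fill in each remaining thin component, using nearly flat discs along the necks and nearly convex bodies elsewhere. The resulting solids are embedded and disjoint, and meet $\widehat M_t$ only in the discs just added.

At time $t_2$ only discs and spheres remain. So $M_{t_2}$ is isotopic to $\widehat M_{t_2}$ together with trivial components. At time $t_1$ there may also be tubes, which are $1$-handles, and tori, each of which is a trivial component with a $1$-handle attached.
\end{proof}

Suppose that all singular points between two regular times are round. By compactness and Lemma \ref{cpt}(2), this time interval can be cut at regular times into finitely many intervals, on each of which the flow is smooth or Proposition \ref{top} applies. In particular,
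\begin{equation}\label{genus}
\text{round singularities preserve orientability and do not raise the genus.}
\end{equation}

\subsection{Existence of a jump paid for by dissipation}
From now on every element of $\cS_g$ is assumed to be $F$-unstable. We first fix some data which do not depend on $\gamma$.

There are $R>1$ and, for each $\Sigma\in\cS_g$, a vector field $V_\Sigma$ on $\R^N$ supported in $B_R$, with these properties:
\begin{enumerate}
\item the $V_\Sigma$ are uniformly bounded in every $C^m$, and $\|V_\Sigma\|_{C^2}\le1$;
\item $Q(V_\Sigma^\perp)<0$, and $V_\Sigma^\perp$ is orthogonal to $y^\perp$ and to every $e^\perp$;
\item \eqref{indep} holds on $\Sigma\cap B_{R/2}$, and $F_{0,1}(\Sigma\cap B_{R/2})>1+\frac52\epsilon_0$.
\end{enumerate}
For a single $\Sigma$ such a choice exists by definition. For nearby shrinkers we restore orthogonality by adding a small field $\chi\cdot(ay+e)$, with $\chi\ge0$ a fixed cutoff function. This is possible by \eqref{indep}. Compactness of $\cS_g$ makes the choices uniform.

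Say that a family $N_t$ is \emph{$\delta$-close to $\Sigma$} if, in $B_{R+5}$ and for each $t\in[-5,-1]$, it is a normal graph over $\Sigma_t$ of $C^2$ norm less than $\delta$. The jump will apply $\Phi=\mathrm{id}+\epsilon V_\Sigma$ at time $-1$.

There is $\tau_0\in(0,\frac1{10})$ such that the following two statements hold for all small $\delta$ and $\epsilon$, provided all slices have entropy at most $32$. First,
\begin{equation}\label{flat}
F_{x,\tau}(N_t)<1+\epsilon_0\qquad\text{for }|x|\le R+4,\quad\tau\le2\tau_0,\quad-5\le t\le-1.
\end{equation}
Second, call a center $X=(x,T)$ \emph{exceptional} if $|x|<R+1$ and $-1<T<-1+\tau_0$. If the family continues from $\Phi(N_{-1})$ as a Brakke flow in $B_{R+3}$, then
\begin{equation}\label{exc}
\Theta_X(t)<1+\epsilon_0\qquad\text{for $X$ exceptional and }-1\le t<T.
\end{equation}
Both hold because these surfaces are uniformly flat at small scales. For \eqref{exc} we also use the localized monotonicity formula \cite{Ec} in $B_2(x)$.

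Define the \emph{box} and its past by
$$\cB=B_{R+3}\times[-4,-1+\tau_0],\qquad\cB^-=B_{R+3}\times[-4,-1].$$

\begin{lem}\label{jump}
Given $\Sigma\in\cS_g$ and $\gamma>0$, there are $\epsilon\in(0,\gamma)$ and $\delta,c>0$ with the following property. If $N_t$ is $\delta$-close to $\Sigma$, and $X=(x,T)$ is not exceptional and has $\tau=T+1>0$, then
\begin{equation}\label{pay}
F_{x,\tau}(\Phi(N_{-1}))-F_{x,\tau}(N_{-1})\le\gamma D_X(\cB^-)-c\sup_{B_R}\rho_{x,\tau}.
\end{equation}
\end{lem}

\begin{proof}
Write $G$ for the left side of \eqref{pay}, and $|X|^2=|x|^2+T^2$. On $\Sigma_t$ we have $\vec H=y^\perp/2t$, so
\begin{equation}\label{defect}
\vec H+\frac{(y-x)^\perp}{2(T-t)}=\frac{(Ty-tx)^\perp}{2t(T-t)}.
\end{equation}

\emph{Centers near the origin.} First take $N_t=\Sigma_t$. Then $G$ is a smooth function of $(\epsilon,X)$, and
$$\partial_\epsilon G|_{\epsilon=0}=\frac1{2\tau}\int_\Sigma\langle Ty+x,V_\Sigma^\perp\rangle\rho_{x,\tau}.$$
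By orthogonality this is $O(|X|^2)$. At $\epsilon=0$ and $X=0$ we have $\partial_\epsilon^2G=Q(V_\Sigma^\perp)<0$. So there are $d_0,c_0,C>0$ such that
$$G\le C\epsilon|X|^2-c_0\epsilon^2\qquad\text{for $|X|\le d_0$ and small $\epsilon$.}$$
By \eqref{defect} and property (3), $D_X(\cB^-)\ge c_0|X|^2$ for these $X$, after decreasing $c_0$. Hence $G\le\gamma D_X(\cB^-)-c_0\epsilon^2$ for small $\epsilon$. Once $\epsilon$ is fixed, this persists with $c_0/2$ in place of $c_0$ for all $\delta$-close families, if $\delta$ is small.

\emph{The other centers.} Let $|X|\ge d_0$ and $t\in[-4,-2]$. The coefficient vector $(T,-tx)/(2t(T-t))$ in \eqref{defect} is then bounded away from zero. On $N_t$ we have $\vec H=y^\perp/2t+O(\delta)$. So by property (3), for small $\delta$,
\begin{equation}\label{lower}
\int_{N_t\cap B_{R+3}}\Big|\vec H+\frac{(y-x)^\perp}{2(T-t)}\Big|^2\ge c_1>0.
\end{equation}
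We claim that if $X$ is not exceptional, then
\begin{equation}\label{kernel}
m:=\sup_{B_R}\big(\rho_{x,\tau}+|\nabla\rho_{x,\tau}|\big)\le C\inf_{1\le\sigma\le3}\ \inf_{B_{R+3}}\rho_{x,\tau+\sigma}.
\end{equation}
Let $a=|x|$, and let $K$ be large depending on $R$. The Gaussian exponent on the left exceeds the one on the right by at most
$$\mathcal E=\frac{(a+R+3)^2}{4(\tau+1)}-\frac{(a-R)_+^2}{4\tau}\le\frac{C(a+1)}{\tau+1}-\frac{(a-R)_+^2}{4\tau(\tau+1)}.$$
The remaining factors have ratio at most $(1+3/\tau)(1+(a+R)/\tau)$. There are three cases.
\begin{itemize}
\item If $a>K(\tau+1)$, then $\mathcal E\le-a/\tau$, which absorbs these factors.
\item If $a\le K(\tau+1)$ and $\tau\ge\tau_0$, then $\mathcal E$ and the factors are bounded above.
\item If $a\le K(\tau+1)$ and $\tau<\tau_0$, then $a\ge R+1$. So $m\le C\tau^{-2}e^{-1/4\tau}\le C$, while the right side of \eqref{kernel} is bounded below.
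\end{itemize}
This proves the claim.

By \eqref{lower} and \eqref{kernel}, $D_X(\cB^-)\ge c_2m$, with $c_2>0$ independent of $\epsilon$ and $X$. On the other hand $|G|\le C\epsilon m$. For small $\epsilon$ we conclude that $G\le\gamma D_X(\cB^-)-\frac12\gamma c_2m$.
\end{proof}

By property (3) we may also assume, with $c_*>0$ independent of $\Sigma$ and $\gamma$, that
\begin{equation}\label{cost}
\iint_{\cB^-}|\vec H|^2\ge c_*\qquad\text{and}\qquad\Theta_{(0,0)}(-2)\ge1+2\epsilon_0.
\end{equation}

\subsection{Construction of the flow and estimation of entropy across jumps}
We may take $\gamma$ small, and in particular $2\gamma\le\epsilon_0$. By compactness there are finitely many $\Sigma_j\in\cS_g$, with data $\Phi_j$ and $\delta_j$ from Lemma \ref{jump}, such that the flow of each $\Sigma\in\cS_g$ is $\delta_j/2$-close to some $\Sigma_j$. Let $c=c(\gamma)>0$ be the least of their constants in \eqref{pay}.

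Fix $r_0>0$, and start with a standard flow from $M$. Suppose that finitely many jumps have been made, each with its box. A center $X_0=(x_0,t_0)$ and a scale $r\ge r_0$, with $t_0\ge5r^2$, are \emph{admissible} if:
\begin{enumerate}
\item $r^{-1}(\cM-X_0)$ is $\delta_j$-close to $\Sigma_j$ for some $j$;
\item the jump time $t_0-r^2$ is regular and later than all previous jump times;
\item the box $X_0+r\cB$ is disjoint from all previous boxes.
\end{enumerate}
The corresponding jump applies the rescaled $\Phi_j$ at time $t_0-r^2$ and restarts the flow by (B1).

A jump of scale $r$ adds at most $C\gamma r^2\le c_*r^2/2$ to the area. By \eqref{cost}, the past of its box has already removed at least $c_*r^2$. The boxes are disjoint, so there can be at most $J=2\operatorname{Area}(M)/(c_*r_0^2)$ jumps.

At each step we choose an admissible pair whose jump time is within $r_0^2/J$ of the infimum of all admissible jump times. We stop when there is none. The resulting piecewise flow $\cM(\gamma,r_0)$ becomes extinct in finite time, and it has this property:
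\begin{enumerate}
\item[$(*)$] For $t$ outside a set of measure at most $r_0^2$, no pair with jump time $t$ is admissible relative to the jumps made before $t$.
\end{enumerate}

Let the $k$-th jump have time $t_k$, scale $r_k$, spatial center $x_k$ and box $\cB_k$. For $X=(x,T)$ with $T>t_k$, put
$$\omega_k(X)=r_k^2\sup_{B_{Rr_k}(x_k)}\rho_{x,T-t_k}.$$

\begin{prop}\label{mono}
The flow $\cM(\gamma,r_0)$ has entropy at most $\Lambda$. If $\Theta_X(t)\ge1+\epsilon_0$, then
\begin{equation}\label{m1}
\tfrac12D_X[0,t]+c\sum_{t_k\le t}\omega_k(X)\le\Theta_X(0)-\Theta_X(t)\le1,
\end{equation}
and the total upward variation of $\Theta_X$ on $[0,t]$ is at most $2\gamma$.
\end{prop}

\begin{proof}
The flow of $M$ has a singular point, so $\Lambda\ge1+3\epsilon_0$. We use induction on the number of jumps. If the entropy is at most $\Lambda$ before a jump, it is at most $32$ until the next one, since the jump is $2$-bi-Lipschitz. No other jump acts inside a given box. So \eqref{exc} is available.

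If $\Theta_X(t)\ge1+\epsilon_0$, then by \eqref{exc} the center $X$ is not exceptional for any jump up to time $t$. By Lemma \ref{jump}, the $k$-th jump increases $\Theta_X$ by at most $\gamma D_X(\cB_k^-)-c\,\omega_k(X)$. Since the boxes are disjoint,
$$\sum_{t_k\le t}D_X(\cB_k^-)\le D_X[0,t].$$
Adding (B3) between the jumps gives \eqref{m1}. The upward variation is at most $\gamma D_X[0,t]\le2\gamma$. Finally, \eqref{m1} gives $\Theta_X(t)\le\Lambda$, which closes the induction.
\end{proof}

Let $X=(x,T)$ be a singular point. By (B4) and Proposition \ref{mono},
\begin{equation}\label{sing}
\Theta_X(t)\ge1+2\epsilon_0\qquad\text{for all }t<T.
\end{equation}
Taking $t=0$ shows that $T\ge T_0$, where $T_0>0$ depends only on $M$. Next, rescale any one of the boxes to $\cB$. If $X$ were in $B_{R+4}\times[-4-\tau_0,-1+2\tau_0]$, then \eqref{flat} at time $\min\{T-\tau_0,-1\}$ would contradict \eqref{sing}. Therefore
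\begin{equation}\label{far}
\text{every singular point has parabolic distance at least $\sqrt{\tau_0}\,r_k$ from $\cB_k$.}
\end{equation}

\subsection{The singularities are round}
In this subsection $\cM_i=\cM(\gamma_i,r_{0,i})$ is a sequence of the flows just constructed, and $X_i=(x_i,T_i)$ is a singular point of $\cM_i$. Given $s_i\to0$, let $\cN_i=s_i^{-1}(\cM_i-X_i)$, restricted to $\{t<0\}$. For a compact set $K\subset\{t<0\}$, let $\sigma_i(K)$ be the sum of the squared scales of those jumps of $\cN_i$ whose supports meet $K$.

By \eqref{far} these scales are bounded, so the pasts of their boxes lie in a larger compact subset of $\{t<0\}$. There $\iint|\vec H|^2$ is bounded, by \eqref{m1}. So \eqref{cost} gives
\begin{equation}\label{sigma}
\sigma_i(K)\le C(K).
\end{equation}

\begin{lem}\label{limit}
Suppose $\gamma_i\sigma_i(K)\to0$ for every $K$. Then $\cN_i$ subconverges to an ancient standard flow of entropy at most $\Lambda$. Near a regular point of the limit, the scales of the jumps of $\cN_i$ are bounded below.
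\end{lem}

\begin{proof}
For a test function $\varphi$ supported in $K$, the jumps change $\int\varphi$ by a total of at most $C\gamma_i\sigma_i(K)\|\varphi\|_{C^1}$. So Brakke's inequality holds for each test function with an error which tends to zero. Such errors do not affect the proofs of the compactness theorem \cite[\S7]{Il} or of the closure theorem for mod $2$ cycles \cite{Wc}. We obtain a limit which is an integral Brakke flow of mod $2$ cycles.

Let $Y$ be a point of density one of the limit. There are a neighborhood $U$ of $Y$ and an earlier time $t'$ such that, for large $i$, the flow $\cN_i$ has $\Theta_Z(t')<1+\epsilon_0$ for all $Z\in U$. By Proposition \ref{mono}, $\Theta_Z<1+2\epsilon_0$ at all later times. So $U$ contains no singular point of $\cN_i$. By \eqref{cost} it also contains no center of a sufficiently small box.

Thus the jumps which meet a smaller neighborhood have scales bounded below. By \eqref{sigma} they are bounded in number, and by hypothesis they tend to the identity in $C^\infty$. Between them we have the curvature estimate of (B4), and pseudolocality \cite{CY} carries a curvature bound for a definite time beyond each of them. So the convergence is smooth near $Y$, and the limit is standard.
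\end{proof}

\begin{prop}\label{window}
Fix $\gamma_i=\gamma$ and let $r_{0,i}\to0$. Suppose that all singular points of $\cM_i$ before time $T_i$ are round. Then there are $s_i\to0$ such that $\cN_i$ subconverges to a round shrinking sphere or cylinder.
\end{prop}

\begin{proof}
By Proposition \ref{mono}, the total variation of $\Theta_{X_i}$ and the sum $\sum_k\omega_k(X_i)$ are bounded independently of $i$. Let $L_i\to\infty$ slowly. By the pigeonhole principle there are $s_i\in[r_{0,i},\sqrt{r_{0,i}}]$ such that the contribution to both from the times
$$s_i^2/L_i\le T_i-t\le L_is_i^2$$
tends to zero.

A jump of $\cN_i$ of scale $r$ which meets $K$ has $\omega_k\ge c(K)r^2$. Hence $\sigma_i(K)\to0$, and Lemma \ref{limit} applies. In the limit $\Theta_{(0,0)}$ is constant, and by \eqref{sing} it exceeds one. So the limit is the flow of a smooth nonflat shrinker $\Sigma$.

The last statement of Lemma \ref{limit} excludes small jumps near the limit, and \eqref{cost} with Proposition \ref{mono} excludes them away from it. Since $\sigma_i(K)\to0$, there are no large ones either. So for large $i$ no jump meets $K$, and the convergence is smooth by (B2). By \eqref{genus}, $\Sigma$ is orientable of genus at most $g$.

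Suppose that $\Sigma$ is not round, so that $\Sigma\in\cS_g$. In $\cN_i$ consider the pairs with center $(0,0)$ and scale $r\in[1,2]$. For large $i$ they all satisfy condition (1) of admissibility. An earlier box which meets one of their boxes has bounded scale by \eqref{far}. Its jump would then lie in a fixed compact subset of $\{t<0\}$, and we have seen that there is no such jump. So condition (3) holds. Condition (2) holds for almost every $r$, by Lemma \ref{cpt}.

In $\cM_i$ these pairs have scales at least $r_{0,i}$, and their jump times fill a set of measure $3s_i^2>r_{0,i}^2$. This contradicts $(*)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{general}]
We claim that there are arbitrarily small $\gamma$ for which some $\cM(\gamma,r_0)$ has only round singularities. Suppose not. The non-round singular points form a compact set, so for all small $\gamma$ and all $r_0$ there is an earliest one.

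Apply Proposition \ref{window} to these points, for each $\gamma$ in a sequence tending to zero, and take a diagonal sequence. We obtain $\gamma_i\to0$, non-round singular points $X_i$, and $s_i\to0$, such that $\cN_i$ converges to a round shrinking sphere or cylinder.

Since $\gamma_i\to0$, \eqref{sigma} shows that Lemma \ref{limit} applies to every further blowup of $\cN_i$ about the origin. By Lemma \ref{exit}, all limits of such blowups lie in $\cK$. But each $X_i$ has a tangent flow given by an element of the compact set $\cS$. So one of these limits is the flow of an element of $\cS$, a contradiction.

Together with Proposition \ref{mono}, this proves statement (2) at the start of this section, which is Theorem \ref{general}. With Proposition \ref{unst} it proves Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bound}]
We may assume $\lambda(M)<2$ and $N\ge N_0$. The flow of Theorem \ref{main} has a singular point $X$, and its density is $\Lambda_1$ or $\Lambda_2$. By \eqref{m1} this density is at most $\lambda(M)$.

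If it equals $\lambda(M)$, then \eqref{m1} shows that there are no jumps before $X$ and that $\Theta_X$ is constant. Then $M$ is a rescaling of the tangent shrinker at $X$, and since $M$ is closed it is a round sphere. This proves the first statement. It also excludes cylindrical singularities when $\lambda(M)\le\Lambda_1$, which proves the second.
\end{proof}

\section{Application to Knotted Surfaces: Proof of Theorem 1.4}

The operations in Proposition \ref{top} can be reversed in time without leaving the class of ribbon surfaces.

\begin{lem}\label{rib}
Among orientable surfaces in $\R^4$, being ribbon is preserved by isotopy, by attaching a $1$-handle, and by adding or deleting a trivial component.
\end{lem}

\begin{proof}
Given a ribbon presentation and a new handle, slide the feet of the new handle off the old tubes. Shrink all the handles towards their core arcs. By general position the cores can be made disjoint, and this gives a ribbon presentation of the new surface.

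A trivial component can be shrunk along its three-ball and moved far away, so it can be added to a presentation. Deleting it, when other components are present, has the same result up to isotopy as moving it next to another component and joining the two by a short standard handle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{knots}]
By Theorem \ref{general} there is a piecewise flow in $\R^4$ from $M$ to the empty surface with only round singularities. Cut its time interval into finitely many pieces, as after Proposition \ref{top}. The jumps are isotopies. Going backwards in time from the empty surface, Proposition \ref{top} and Lemma \ref{rib} show that $M$ is ribbon.

If $\lambda(M)\le\Lambda_1$, the argument for Corollary \ref{bound} excludes cylindrical singularities. Near a spherical singular point the flow consists of one nearly round component, inside a ball which misses all the others. So, apart from isotopies, the flow only deletes trivial components. Hence $M$ is a trivial link of spheres.
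\end{proof}

\section{Concluding Remarks.}

The main question left open here is whether alternative (2) of Theorem \ref{general} occurs. Proposition \ref{unst} needs a spare direction, so it says nothing about a shrinker which spans $\R^4$. If the only orientable $F$-stable shrinkers in $\R^4$ of entropy less than $2$ are planes and round spheres, then Theorem \ref{knots} becomes unconditional. The M\"obius band of \cite{BLZ} shows that any general classification must use orientability.

Our jumps are small in a scale invariant norm, and they occur at positive times. We do not prove that a single perturbation of the initial surface suffices.

The bound $\lambda<2$ is what makes all tangent flows smooth and of multiplicity one. Above it, branched and multiply covered shrinkers may appear, and Lemma \ref{jump} does not apply to them. It would be interesting to know whether Theorem \ref{main} holds for every immersed two-sphere, as its analogue for curves does \cite{Su}.

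\end{document}
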